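# Lefschetz fibrations over the sphere: infinite families, divisible fibers, and undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed symplectic 4-manifold has a blow-up which, for every sufficiently large $g$, carries infinitely many pairwise non-isomorphic genus-$g$ Lefschetz pencils. We show that the possible divisibilities of the fiber class of a genus-$g$ Lefschetz fibration over the sphere are exactly the divisors of $g-1$. In particular, fibrations with no section, even homologically, exist in every genus $g\ge3$. Finally, we show that the isomorphism problem for Lefschetz fibrations is undecidable in every fixed genus $g\ge6$.

## 1. Introduction

All Lefschetz fibrations on closed manifolds are over $S^2$. They are relatively minimal, have at least one critical point, and have distinct critical values. A *pencil* is obtained by blowing down a nonempty set of disjoint sections of square $-1$. An *isomorphism* is a pair of orientation-preserving diffeomorphisms of the total space and the base that commute with the projections.

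By the theorems of Donaldson and Gompf, symplectic 4-manifolds are described by Lefschetz pencils, and hence by positive Dehn twist factorizations. We address three basic questions about this description.

### How many fibrations can one manifold have?

Baykur and Hayano [BH, Question 6.4], following Park and Yun [PY], asked for infinitely many non-isomorphic Lefschetz fibrations of one genus on a symplectic 4-manifold. Problem 4.98 of [K3] asks whether every symplectic 4-manifold has infinitely many inequivalent genus-$g$ pencils for large $g$.

Baykur [B] obtained any *finite* number on blow-ups of manifolds that are not rational or ruled, with the number of blow-ups depending on the number of pencils. The only infinite families I know of are those of Lee and Serván [LS]. They live on ruled surfaces over a curve of genus $h\ge2$ and on their four-fold blow-ups, and have fiber genus $2h$.

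**Theorem A.** *Let $(X,\omega)$ be any closed connected symplectic 4-manifold. There are integers $N$ and $g_0$ such that, for every $g\ge g_0$, the manifold $X\#N\overline{\mathbb{CP}}{}^2$ carries infinitely many genus-$g$ Lefschetz pencils with the following properties.*

1. *They have the same base points and homologous fibers.*
2. *Their fibers are symplectic for a single symplectic form, which is deformation equivalent to a blow-up of $\omega$.*
3. *The Lefschetz fibrations obtained by blowing up the base points are pairwise non-isomorphic. Hence so are the pencils.*

This answers both questions for every symplectic 4-manifold up to blow-up. It includes simply connected examples, and it gives the odd genus examples asked for in [LS].

### Is the fiber class primitive?

Whether every Lefschetz fibration has a section [K3, Problem 2.22] was recently settled by Baykur and Hamada [BHa], who found counterexamples of genus 7 and 9. Their examples still have *homological sections*, that is, classes meeting the fiber algebraically once. Write $m(f)$ for the divisibility of the fiber class in $H_2/\text{torsion}$. A homological section exists exactly when $m(f)=1$. I know of no earlier example with $m(f)>1$.

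**Theorem B.** *Let $g\ge2$ and $d\ge1$. There is a genus-$g$ Lefschetz fibration with $m(f)=d$ if and only if $d$ divides $g-1$. For $d\ge2$ it can be chosen simply connected and with irreducible fibers. In particular, for every $g\ge3$ there is a genus-$g$ Lefschetz fibration with no section and no homological section.*

By [BHa, Theorem B], a multisection of degree $n\ge2$ exists exactly when $m(f)\mid n$. So Theorem B also determines which sets of multisection degrees $n\ge 2$ occur in each genus.

### Can factorizations be compared algorithmically?

The decidability of Hurwitz equivalence for positive Dehn twist factorizations is asked in [A2]. Liberman and Teicher [LT] proved undecidability for braid factorizations with unrestricted factors.

**Theorem C.** *Fix $g\ge6$. No algorithm decides whether two factorizations of $1\in\operatorname{Mod}(\Sigma_g)$ into positive Dehn twists are Hurwitz equivalent. The same holds if global conjugation is also allowed. Thus the isomorphism problem for genus-$g$ Lefschetz fibrations is undecidable.*

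**What is not proved.** Theorem A uses blow-ups, so Problem 4.98 remains open for $\mathbb{CP}^2$ itself. Our pencils have reducible fibers with a component containing no base point, as the definitions in [BH, GS, LS] allow. Theorem B does not decide whether every genus-2 fibration has a section.

The three proofs are independent, and notation is local to each section.

## 2. Proof of Theorem A

We start from a Lefschetz fibration $\pi$ on a blow-up of $X$. We build a second pencil in which three parallel fibers of $\pi$, each blown up once, are components of reducible fibers. We then wind one of these components $k$ times around another. This leaves the symplectic manifold unchanged, but the pencil determines $k$ up to finite ambiguity.

The winding is a fibered Luttinger surgery, or partial conjugation (see [A2]). Detecting braided surfaces by rim tori in a fiber sum is an idea of Fintushel and Stern [FS1]. Exceptional spheres are used as invariants of fibrations in [B, BH].

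### 2.1. A holomorphic pencil

Perturb $\omega$ so that its class is rational. By Donaldson [D], with Smith's refinement that all fibers can be taken irreducible [S], a blow-up $\widetilde X$ of $X$ has a Lefschetz fibration $\pi$ with symplectic irreducible fibers of some genus $h\ge2$ and a section of square $-1$. Its monodromy is a relation
$$t_{v_1}\cdots t_{v_n}=t_\delta \tag{1}$$
on a genus-$h$ surface with one boundary curve $\delta$. Here $n\ge1$ and the $v_i$ are nonseparating.

Let $y:\Sigma\to\mathbb P^1$ be a hyperelliptic curve of genus $h$, such that $0$ is a branch value and $\infty$ is not. Put $p=y^{-1}(0)$. We write points of $\Sigma\times\mathbb P^1$ as $(x,w)$. Fix a nonseparating curve $\gamma\subset\Sigma$ with closed annular neighborhoods $U\subset\operatorname{int}U'$ containing no ramification point of $y$. Put
$$K=U'\times\{1/3\le|w|\le3\}.$$

Fix integers $s\ge4$ and $m>2s$. Choose distinct points $w_0,\dots,w_{s-1}\in\mathbb C$, with $w_1=0$, with $|w_2|$ small, and with all the others large. Set
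$$r(w)=w(w-w_2)\prod_{j\ne1,2}(1-w/w_j),\qquad f=\frac{A(w)\,y+r(w)^2B(w)}{C(w)\,y+r(w)^2D(w)}.$$
Here $A,C$ are polynomials of degree at most $m$, and $B,D$ have degree at most $m-2s$. Let $\Theta=AD-BC$. For a branch value $e$ of $y$, let $\varphi_e(w)$ be the function obtained by putting $y=e$ in $f$. Thus $\varphi_0=B/D$. We require:

* **(i)** $\Theta$ has $2m-2s$ distinct roots, none equal to a $w_j$, and $A/C$ takes distinct values at the $w_j$.
* **(ii)** Each $\varphi_e$ has full degree ($m$ if $e\neq 0$, and $m-2s$ if $e=0$). Its critical points are simple, and none is a root of $r\Theta$.
* **(iii)** On $K$, the map $f$ is as $C^1$-close to $y$ as we wish.

Conditions (i) and (ii) hold for generic $(A,B,C,D)$. For (i), one can already take $B=0$. For (ii) with $e\ne0$, use $A_e=Ae+r^2B$, $C_e=Ce+r^2D$, $B$ and $D$ as independent parameters, and note that $e\Theta=A_eD-BC_e$. Choose $\varphi_e=A_e/C_e$ generic, and then choose $B/D$ to differ from it at its critical points. For $e=0$, choose $B/D$ first and then $A/C$.

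Condition (iii) holds when $r$ is close to $w^2$ on $|w|\le3$ and $(A,B,C,D)$ is close to $(w^4,0,0,1)$. So the three conditions can be met together.

Let $Y$ be the blow-up of $\Sigma\times\mathbb P^1$ at the $s$ points $(p,w_j)$. Let $E_j$ be the exceptional curves and $R_j$ the proper transform of $\Sigma\times\{w_j\}$. Then $R_j^2=-1$.

**Lemma 1.** *On $Y$, the pencil $f$ has $4(m-s)$ simple base points, nondegenerate critical points, essential vanishing cycles, and genus*
$$g=(h+1)m-s-1. \tag{2}$$
*The $R_j$ lie in distinct fibers. On $R_j\cup E_j$ there is no base point, and the only critical point is $R_j\cap E_j$.*

*Proof.* First work away from $w=w_j$. There $f$ is the pullback of a function $\bar f(y,w)$ on $\mathbb P^1\times\mathbb P^1$ whose level curves have degree one in $y$. If $w$ is not a root of $\Theta$, including $w=\infty$, then $\bar f(\cdot,w)$ is a Möbius transformation.

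Consider the line $w=\mathrm{const}$ at a root of $\Theta$. Since the root is simple, this line contains exactly one base point, which is simple, and it occurs with multiplicity one in one level curve. The rest of that curve meets the line once, transversally, giving one node. By (ii), neither the base point nor the node lies on a branch line $y=e$. They therefore lift to two simple base points and two nodes of $f$.

The other critical points of $f$ lie over critical points of the $\varphi_e$. There $f=\bar f(e+\xi^2,w)$ in a local coordinate $\xi$ on $\Sigma$. The Hessian $\operatorname{diag}(2\partial_y\bar f,\varphi_e'')$ is nondegenerate by (ii).

Near $w_j$, use $z=r(w)$ as a coordinate and put $\zeta=z^2/y$. Then $\zeta$ is a holomorphic map to $\mathbb P^1$ near $R_j\cup E_j$, and
$$f=\Phi(z,\zeta):=\frac{A+B\zeta}{C+D\zeta},\qquad R_j=\{z=\zeta=0\}. \tag{3}$$
By (i), $\Phi$ is Möbius in $\zeta$, and the values $f(R_j)$ are distinct. In a local coordinate on the target, $\Phi_z(0,0)\ne0$. This follows from (ii), because $\varphi_e=\Phi(z,z^2/e)$ for $e\ne0$. Hence $f$ is a submersion along $R_j\setminus E_j$.

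At $R_j\cap E_j$, take coordinates $(\xi,u)$ with $y=\xi^2$ and $z=\xi u$. Then $f=\Phi(\xi u,u^2)$ has a nondegenerate critical point. The only other critical point of $f|_{E_j}$ is $u=\infty$. There $f$ is a submersion, because $\varphi_0'(w_j)\ne0$.

The fiber class is $2[\mathbb P^1]+m[\Sigma]-2\sum E_j$, and adjunction gives (2).

The only rational curves in $Y$ are the $E_j$ and the proper transforms of the rulings $\{x\}\times\mathbb P^1$. The map $f$ is nonconstant on the $E_j$ and on the ruling through $p$. Any other ruling lying in a fiber would contain $m\ge2$ base points. So after blowing up the base points no fiber contains a $(-1)$-sphere, and all vanishing cycles are essential. ∎

We separate the critical values in §2.3.

### 2.2. Inserting $\widetilde X$

Write $\pi$ also for the projection to the $w$-line. At a point where $f$ and $\pi$ are both submersions, call $f$ *positive* if one of the following holds:

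* $d\pi$ is an orientation-preserving isomorphism on $\ker df$;
* $\ker df=\ker d\pi$ as oriented planes.

The first alternative is symmetric in $f$ and $\pi$. A holomorphic submersion is positive. We modify $f$ twice, keeping it positive.

**First modification.** By (iii) and a fixed cutoff function, we can change $f$ in the interior of $K$ so that it remains $C^1$-close to $y$ and
$$f(x,w)=y(x)\quad\text{on }U\times\{1/2\le|w|\le2\}. \tag{4}$$
Since $y$ is a submersion on $U'$, the new map is a positive submersion on $K$.

**Second modification.** Choose a small closed disk $\Delta$ about $w_0$, disjoint from $|w|\le3$ and from the other $w_j$. Take it so small that over $\Delta$ there is no base point and no critical point except $R_0\cap E_0$.

For small $\varepsilon>0$, choose a smooth nondecreasing function $\rho(t)$ that vanishes near $0$, equals $1$ for $t\ge\varepsilon$, and satisfies $t\rho'(t)\le\varepsilon$. Over $\Delta$, replace (3) by
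$$f=\Phi(z,\rho\zeta),\qquad \rho=\rho\big(\sqrt{|z|^2+|\zeta|^2}\big).$$
Then
$$df=\Phi_z\,dz+\Phi_\zeta\,(\rho\,d\zeta+\zeta\,d\rho).$$
We check that $f$ is a positive submersion at each point of the modified region other than $R_0\cap E_0$.

* Suppose $\rho>0$ and $d\zeta\ne0$ on $\ker d\pi$. For fixed $z$, the map $\zeta\mapsto\rho\zeta$ is an orientation-preserving local diffeomorphism. So $df$ is an orientation-preserving isomorphism on $\ker d\pi$.
* Suppose $\rho=0$. Then $d\rho=0$, and $df=\Phi_z\,dz$.
* Suppose $d\zeta$ vanishes on $\ker d\pi$. Then the point lies on $R_0$, where $d\zeta=0$, or over a branch value $e\ne0$, where $d\zeta=(2z/e)\,dz$. Thus $df=L\circ dz$, where $L$ is a real linear map within $O(\varepsilon)$ of multiplication by $\Phi_z(0,0)$.

The same computation applies to the cutoffs $1-\tau+\tau\rho$ for $0\le\tau\le1$, and the critical point $R_0\cap E_0$ stays nondegenerate. So both modifications are deformations through pencils, and they do not change the genus or the vanishing cycles.

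For small $\varepsilon'$ we now have $f=\Phi(z,0)$ near the set
$$Z=\{|z|\le\varepsilon',\ |\zeta|\le\varepsilon'\}.$$
Thus $f$ and $\pi$ agree near $Z$, up to a holomorphic change of coordinate on the target.

The map $\pi|_Z$ is a Lefschetz fibration over a disk. Its fiber is $\Sigma$ minus a disk about $p$, and its only vanishing cycle is parallel to the boundary. By (1), we can replace $Z$ by the fibration $Z'$ over the same disk with vanishing cycles $v_1,\dots,v_n$. We identify the fibers so that $v_1$ meets $\gamma$ once. Both $\pi$ and $f$ extend over $Z'$.

If we blow down $E_1,\dots,E_{s-1}$ in the resulting manifold, the map $\pi$ has monodromy $t_{v_1}\cdots t_{v_n}$. Lefschetz fibrations of genus at least two are determined by their monodromy [Ma], so this is $(\widetilde X,\pi)$. Therefore $f$ is a genus-$g$ pencil on
$$X_1=\widetilde X\#(s-1)\overline{\mathbb{CP}}{}^2.$$
Its vanishing cycles are essential, since the new ones $v_i$ are nonseparating.

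### 2.3. The symplectic form

Let $\sigma$ be the round area form on the $w$-line. The Thurston–Gompf construction [GS, Theorem 10.2.18] gives a closed 2-form $\eta$ on $\widetilde X$, positive on the fibers of $\pi$, such that
$$\Omega=\eta+\kappa\,\pi^*\sigma$$
is symplectic for all large $\kappa$. The construction patches local forms using a partition of unity on the base. So over $\mathbb P^1\setminus\Delta$ we may take $\eta$ to be the pullback of an area form $\omega_\Sigma$. The deformation class of a compatible form is determined by the fibration [G2]. Hence $\Omega$ is deformation equivalent to a blow-up of $\omega$.

For large $\kappa$, the form $\Omega$ is positive on the fibers of $f$. There are three regions to check.

* In $Z'$, the fibers of $f$ are fibers of $\pi$.
* On the compact set $K\cup(\pi^{-1}\Delta\setminus\operatorname{int}Z')$, the map $f$ is positive. So $\pi^*\sigma\ge0$ on $\ker df$, and $\eta>0$ on $\ker df$ wherever equality holds. Compactness gives the claim.
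* Elsewhere, $f$ is holomorphic and $\Omega$ is Kähler.

Replace $\gamma$ by a nearby parallel curve, and $U$ by a thinner annulus around it, so that
$$V=U\times\{|w|\le1\}$$
contains no base point. Property (4) still holds.

Make small Kähler blow-ups at the points $(p,w_j)$ with $j\ge1$, and at any chosen base points. These do not change $\Omega$ on $V$, and the fibers stay symplectic. We keep the name $\Omega$.

Finally, separate the critical values by adding small constants times bump functions to $f$ near the critical points that do not lie on an $R_j$. The fibers stay symplectic, (4) is unaffected, and $R_1,R_2,R_3$ remain components of distinct reducible fibers.

### 2.4. Twisting

Let $\ell:U\to\mathbb R/2\pi\mathbb Z$ be a smooth map that vanishes near $\partial U$ and winds once along an arc crossing $U$. For $k\in\mathbb Z$, define
$$\Psi_k(x,w)=(x,e^{ik\ell(x)}w)\ \text{ on }V,\qquad f_k=\begin{cases}f\circ\Psi_k&\text{on }V,\\ f&\text{elsewhere.}\end{cases}$$
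By (4), the two formulas agree near $\partial V$.

Each fiber of $f_k$ is obtained from the corresponding fiber of $f$ by cutting along finitely many circles $\{x\}\times\{|w|=1\}$ and regluing by rotations. So corresponding fibers are homeomorphic. Hence $f_k$ is a relatively minimal genus-$g$ Lefschetz pencil with the same base points and critical values as $f$. The fiber class is unchanged because $H_2(V)=0$.

On $V$ write $\Omega=\omega_\Sigma+d\mu\wedge d\theta$, where $\theta=\arg w$ and $\mu$ is a smooth function of $|w|^2$. Let $\chi$ be a function of $|w|^2$ that equals $\mu$ for $|w|\le2/3$ and vanishes near $|w|=1$. Put
$$\Omega_t=\Omega+t\,d(\chi\,d\ell),\qquad t\in\mathbb R.$$
Then $\Omega_t^2=\Omega^2$, so these are cohomologous symplectic forms.

The form $\Omega_k$ is positive on the fibers of $f_k$. In the part of $V$ where $|w|\le2/3$, it equals $\Psi_k^*\Omega$. In the part where $|w|\ge1/2$, the fibers lie in the rulings, on which $d\ell$ vanishes.

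By Moser's theorem, an isotopy supported in $V$ carries $\Omega_k$ to $\Omega$. After these isotopies, all the $f_k$ have $\Omega$-symplectic fibers. The isotopies do not change isomorphism classes, so we ignore them below.

### 2.5. Distinguishing the fibrations

For a closed surface $R$ in a closed oriented 4-manifold $M$, let
$$\mathcal E(R)\subset H_2(M\setminus R;\mathbb Z)$$
be the set of classes represented by smoothly embedded $(-1)$-spheres in $M\setminus R$.

Given a Lefschetz fibration on $M$, consider components $R,R',R''$ of three distinct reducible fibers such that $\mathcal E(R)$ is finite. Let $I$ be the set of divisibilities of all nonzero classes
$$[R']+e'-[R'']-e''\in H_2(M\setminus R;\mathbb Z)/\text{torsion},\qquad e',e''\in\mathcal E(R),$$
taken over all such triples. Then $I$ is a **finite** set of positive integers, and it is an isomorphism invariant of the fibration.

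Now let $M$ be the blow-up of $X_1$ at all base points, and regard each $f_k$ as a fibration on $M$. The surfaces $R_1$ and $R_3$ are fiber components of every $f_k$. So is the surface $R_2^k$ obtained from $R_2$ by replacing $U\times\{w_2\}$ with the graph $w=e^{-ik\ell(x)}w_2$. Let
$$T=\gamma\times\{|w|=1\}.$$

**Lemma 2.** *The class $[T]$ is nonzero and primitive in $H_2(M\setminus R_1)/\text{torsion}$, and*
$$[R_2^k]+[E_2]-[R_3]-[E_3]=\pm k[T].$$

*Proof.* Take the vanishing thimble of $v_1$ for $\pi$, over an arc that ends at $w=0$ and crosses $|w|=1$ once. Its boundary lies on $R_1$. It meets $T$ transversally in one point, because $v_1$ meets $\gamma$ once. The intersection pairing $H_2(M\setminus R_1)\times H_2(M,R_1)\to\mathbb Z$ gives the first claim.

In the complement of $R_1$, both $R_2+E_2$ and $R_3+E_3$ are homologous to a regular fiber of $\pi$. The difference $R_2^k-R_2$ is a cycle in $U\times\{|w|=|w_2|\}$. The second homology of this set is generated by a torus isotopic to $T$. The coefficient of the cycle is, up to sign, the winding number $k$. ∎

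**Lemma 3.** *The set $\mathcal E(R_1)$ is finite.*

*Proof.* Blow up $4h+3$ points on a smooth curve of bidegree $(2,h+1)$ in $\mathbb P^1\times\mathbb P^1$. This gives a simply connected Kähler surface $P$ containing a genus-$h$ curve $C_P$ of square $1$. Since $R_1$ is symplectic of genus $h$ and square $-1$, we can form the symplectic sum [G1]
$$\widehat M=M^\circ\cup_\partial P^\circ,$$
where $M^\circ$ and $P^\circ$ are the complements of tubular neighborhoods of $R_1$ and $C_P$.

We have $H_3(P^\circ,\partial)\cong H_3(P,C_P)=0$, so $H_2(\partial)\to H_2(P^\circ)$ is injective. By Mayer–Vietoris, $H_2(M^\circ)\to H_2(\widehat M)$ is injective.

Since $R_1^2<0$ and $b^+(M)>0$, there is a class of positive square in $M^\circ$. The torus $T$ is isotopic into $\partial M^\circ$, so it has square zero and is orthogonal to this class. By Lemma 2 it is not torsion in $\widehat M$. Hence $b^+(\widehat M)>1$.

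The set of Seiberg–Witten basic classes of $\widehat M$ is therefore finite and invariant under orientation-preserving diffeomorphisms. By Taubes [T], it contains the canonical class $c$.

If $e$ is represented by a smooth $(-1)$-sphere, then the reflection $a\mapsto a+2(a\cdot e)e$ is induced by a diffeomorphism. So $2(c\cdot e)e$ is a difference of two basic classes. The integer $c\cdot e$ is odd, hence nonzero. This leaves finitely many possibilities for $e$ in $H_2(\widehat M)$, and therefore in $H_2(M^\circ)$. ∎

By Lemmas 2 and 3, $k\in I(f_k)$ for every $k\ge1$. Since $I$ is a finite set, each isomorphism class contains only finitely many of these $f_k$. So infinitely many of them are pairwise non-isomorphic.

It remains to choose the parameters. Let $g\ge g_0:=(h+1)(2h+9)$. Choose $s\in\{4,\dots,h+4\}$ such that $h+1$ divides $g+s+1$, and define $m$ by (2). Then $m>2h+9>2s$. Blow up $h+4-s$ of the $4(m-s)$ base points. Some base points remain, and the pencils now live on
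$$\widetilde X\#(h+3)\overline{\mathbb{CP}}{}^2,$$
which does not depend on $g$. This proves Theorem A. ∎

## 3. Proof of Theorem B

Here and in §4 we use standard facts about mapping class groups [FM], together with the following relation. It is due to Matsumoto, Cadavid, Korkmaz and Gurtas; see [Ma, Ko, Gu, FS2] and the appendix of [BH].

**Fact M.** *Let $h,n\ge1$ and $g=2h+n-1$. Let $q:\Sigma_g\to\Sigma_h$ be the double cover with $2n$ branch points whose branch cuts lie in a disk, and let $\iota$ be its deck involution. Then $\iota$ is a product of positive Dehn twists about essential curves that normally generate $\ker q_*\subset\pi_1\Sigma_g$. For $n\ge2$ these curves are nonseparating.*

The assertion about $\ker q_*$ follows from the usual description. The curves are preimages of arcs between branch points, so they lie in $\ker q_*$. The square of the product defines a fibration with a section on $(\Sigma_h\times S^2)\#4n\overline{\mathbb{CP}}{}^2$. So killing the curves gives $\pi_1\Sigma_h$, which is Hopfian.

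### 3.1. Necessity

Suppose that the fiber class is $da$ modulo torsion, and let $c$ be the canonical class of a compatible symplectic form. Then $a^2=0$, and adjunction gives $c\cdot a=(2g-2)/d$. Since $c$ is characteristic, this number is even. Thus $d\mid g-1$.

The case $d=1$ is realized by any fibration with a section. From now on assume $d\ge2$ and $d\mid n$, where $n=g-1$.

### 3.2. Good curves

Draw parallel horizontal circles $x_0,\dots,x_n$ on a torus. Between $x_{i-1}$ and $x_i$, replace a disk by a one-holed torus $H_i$ with boundary $\delta_i$. Put a base point $*$ between $x_n$ and $x_0$. The result is a closed surface $\Sigma$ of genus $g$.

Define $\eta:H_1(\Sigma)\to\mathbb Z/d$ to be $1$ on $x_0$, and $0$ on a vertical circle and on the homology of each $H_i$. Let $G\subset\operatorname{Mod}(\Sigma,*)$ be the stabilizer of $\eta$.

Call a simple closed curve $c\subset\Sigma\setminus*$ *admissible* if it is nonseparating and $\eta(c)=0$. Call it *good* if, in addition, $\eta$ is surjective on $c^\perp\subset H_1(\Sigma)$. The twists about good curves generate a normal subgroup $\Gamma$ of $G$.

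**Lemma 4.** *The following hold for any pointed closed surface of genus $g\ge 2$ and any surjection $\eta$.*

1. *$G$ acts transitively on good curves.*
2. *Finitely many good curves normally generate $\ker(\eta:\pi_1(\Sigma\setminus*)\to\mathbb Z/d)$.*

*Proof.* Extend a good curve $c$ to a geometric symplectic basis $a_1,b_1,\dots,a_g=c,b_g$. The group $\operatorname{Sp}(2g-2,\mathbb Z)$ acts transitively on surjections to $\mathbb Z/d$. So we can arrange that $\eta(a_1)=1$ and that $\eta$ vanishes on all the other basis curves, except possibly $b_g$.

Let $c'$ be a curve in the class $a_1+a_g$, disjoint from $a_1$ and $c$. Applying $t_{c'}t_{a_1}^{-1}$ to the basis fixes $c$, changes $\eta(b_g)$ by $\pm1$, and changes no other value of $\eta$. So we can also arrange $\eta(b_g)=0$. Any two such bases differ by an element of $G$. This proves (1).

For (2), the curves $a_i,b_i$ with $i\ge2$ are good, and so is a band sum of $b_1$ and $a_2$. Killing them leaves the cyclic group generated by $a_1$. A simple curve in the primitive class $da_1+a_2$ is also good, and it kills $a_1^d$. ∎

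The next lemma is the only place where the condition $d\mid g-1$ is used.

**Lemma 5.** *Let $x$ be the horizontal loop through $*$. Then $\operatorname{Push}(x)\in\Gamma$.*

*Proof.* Put $P_i=t_{x_{i-1}}t_{x_i}^{-1}$. These classes act trivially on homology, so they lie in $G$. Their product is
$$P_1\cdots P_n=t_{x_0}t_{x_n}^{-1}=\operatorname{Push}(x)^{\pm1}.$$
Since $d\mid n$, it suffices to show that the $P_i$ are all equal in $G/\Gamma$ and that $P_1^d\in\Gamma$.

Join $H_i$ to $H_{i+1}$ by a band crossing $x_i$ once. A neighborhood of the union is a genus-2 subsurface $S_i$ with one boundary curve $\epsilon_i$. Every nonseparating curve in $S_i$ is good, because $\eta$ vanishes on $S_i$ and $S_i$ is disjoint from $x_{i-1}$. Hence $\operatorname{Mod}(S_i)\subset\Gamma$.

Let $\sigma\in\operatorname{Mod}(S_i)$ be a half twist exchanging $H_i$ and $H_{i+1}$. For one of the two directions of twisting, the lantern relation reads
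$$t_{x_{i-1}}t_{x_{i+1}}t_{\delta_i}t_{\delta_{i+1}}=t_{x_i}t_{\sigma(x_i)}t_{\epsilon_i}.$$
Therefore
$$(\sigma P_i\sigma^{-1})P_{i+1}^{-1}=t_{\epsilon_i}t_{\delta_i}^{-1}t_{\delta_{i+1}}^{-1}\in\Gamma,$$
and $P_i=P_{i+1}$ in $G/\Gamma$.

Now let $\Sigma'$ be obtained from $\Sigma$ by replacing $H_1$ with a disk. It has genus $g-1\ge2$, and $\eta$ descends to it. Pushing the handle $H_1$ along a loop in $\Sigma'\setminus*$ gives a mapping class of $(\Sigma,*)$, well defined up to powers of $t_{\delta_1}\in\Gamma$. For a simple loop $c$ this class is $t_{c_+}t_{c_-}^{-1}$, where $c_\pm$ are the parallel copies of $c$ on the two sides of $H_1$. We obtain a homomorphism
$$\pi_1(\Sigma'\setminus*)\to G/\Gamma.$$

If $c$ is good in $\Sigma'$, then $c_\pm$ are good in $\Sigma$. By Lemma 4(2), the homomorphism factors through $\mathbb Z/d$. It sends the horizontal loop to $P_1^{\pm1}$. Hence $P_1^d\in\Gamma$. ∎

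### 3.3. Making the relation positive

Fact M with $h=1$ gives a positive factorization of $1\in\operatorname{Mod}(\Sigma)$ with nonseparating curves. The classes in $H^1(\Sigma;\mathbb Z)$ that vanish on all its curves form a direct summand $L$ of rank two.

Let $c$ be one of these curves. Modulo any prime, the classes vanishing on $c^\perp$ form a line. By the Chinese remainder theorem, some element of $L$ is therefore surjective modulo $d$ on $c^\perp$. After conjugating the factorization, we may assume that this element reduces to $\eta$. Then all the curves are admissible and $c$ is good.

Let $J=\ker\eta\subset\pi_1(\Sigma,*)$, and put $\bar G=G/\operatorname{Push}(J)$. Lift the factorization to $\operatorname{Mod}(\Sigma,*)$. Its product is a point push, so its $d$-th power is trivial in $\bar G$. Thus $t_c^{-1}$ equals, in $\bar G$, a positive word in admissible twists. By Lemma 4(1), the same holds for every good curve. Hence every element of $\Gamma$ equals such a word in $\bar G$.

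Choose good curves $c_1,\dots,c_l$ that normally generate $J$. Apply the last statement to $(t_{c_1}\cdots t_{c_l})^{-1}\operatorname{Push}(x)$, which lies in $\Gamma$ by Lemma 5. We obtain
$$t_{c_1}\cdots t_{c_l}t_{c_{l+1}}\cdots t_{c_r}=\operatorname{Push}(\mu),\qquad\eta(\mu)=1,$$
with all $c_i$ admissible. Forgetting $*$ gives a genus-$g$ Lefschetz fibration $f:M\to S^2$ with irreducible fibers.

Let $F$ be a regular fiber. Then
$$\pi_1(M\setminus F)=\pi_1\Sigma/\langle\!\langle c_1,\dots,c_r\rangle\!\rangle=\pi_1\Sigma/J=\mathbb Z/d.$$
The point $*$ defines a section over the complementary disk. The boundary of this section is null-homotopic in $M\setminus F$, and it differs from a meridian of $F$ by $\mu^{\pm1}$ (see also [BHa, §2.2]). So the meridian generates $\mathbb Z/d$, and $M$ is simply connected.

In the exact sequence
$$H_2(M)\xrightarrow{\ \cdot F\ }\mathbb Z\longrightarrow H_1(M\setminus F)=\mathbb Z/d\longrightarrow0,$$
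the first map has image $d\mathbb Z$. By Poincaré duality, $m(f)=d$. ∎

**Example.** Divisibility by 2 in genus 3 can also be seen holomorphically. Let $q_0,q_1,q_2$ be general forms of bidegree $(2,1)$ in $(y,t)\in\mathbb P^1\times\mathbb P^1$, and put
$$M=\{[z_0^2:z_1^2:z_2^2]=[q_0:q_1:q_2]\}\subset\mathbb P^2\times\mathbb P^1\times\mathbb P^1.$$
This is a smooth $(\mathbb Z/2)^2$-cover branched along three transverse curves. The projection to $t$ has genus-3 fibers. Its critical points are nodes, lying over the crossings of the branch curves and over their tangencies with the lines $t=\mathrm{const}$. If $H_z,H_y$ are the hyperplane classes, the defining equation gives $[F]=2(H_z-H_y)$.

## 4. Proof of Theorem C

Triviality is undecidable for finite presentations $Q=\langle x_1,x_2\mid r_1,\dots,r_l\rangle$ on two generators. This is the Adian–Rabin theorem in Gordon's form [Mi, §3]. It remains undecidable for perfect $Q$, since the abelianization is computable.

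From a perfect presentation we construct two factorizations. They are Hurwitz equivalent if $Q=1$, and they define non-isomorphic fibrations otherwise. The construction uses Mihailova's subgroups of $F_2\times F_2$; compare [LT].

### 4.1. Two properties of twisted fiber sums

Apply Fact M with $h=\lfloor g/2\rfloor\ge3$. Let $W$ be the resulting positive factorization of $\iota^2=1$. Choose a genus-3 subsurface $S\subset\Sigma_h$ with one boundary component, disjoint from the branch cuts. Then $q^{-1}(S)=S_+\sqcup S_-$.

For $\alpha,\beta\in\operatorname{Mod}(S)$, let $(\alpha,\beta)\in\operatorname{Mod}(\Sigma_g)$ act by $\alpha$ on $S_+$ and by $\beta$ on $S_-$. Conjugation by $\iota$ exchanges the two entries. Let $W_\alpha$ be $W$ with every factor conjugated by $(\alpha,1)$. For a finite list $\mathcal T\subset\operatorname{Mod}(S)$ containing $1$, set
$$V(\mathcal T)=\prod_{\alpha,\beta\in\mathcal T}W_{\alpha\beta}.$$

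**Lemma 6.** *If $\psi$ lies in the commutator subgroup of $\langle\mathcal T\rangle$, then $V(\mathcal T)\,W$ and $V(\mathcal T)\,W_\psi$ are Hurwitz equivalent.*

*Proof.* Let $H$ be the group generated by the factors of $V(\mathcal T)$. For each $\alpha\in\mathcal T\mathcal T$, it contains
$$(\alpha,1)\,\iota\,(\alpha,1)^{-1}\cdot\iota^{-1}=(\alpha,\alpha^{-1}).$$
So for $\alpha,\beta\in\mathcal T$ it contains
$$(\alpha,\alpha^{-1})(\beta,\beta^{-1})(\beta\alpha,\alpha^{-1}\beta^{-1})^{-1}=([\alpha,\beta],1).$$
Conjugating repeatedly by the elements $(\alpha,\alpha^{-1})^{\pm1}$ gives the normal closure of these commutators in $\langle\mathcal T\rangle\times 1$. Hence $(\psi,1)\in H$.

A block whose product is $1$ can be moved past a factor $t$ by Hurwitz moves without changing $t$. This can be done either leaving the block unchanged or conjugating it by $t^{\pm1}$ (cf. [A1, Lemma 6]). So the last block $W$ can be conjugated by any element of $H$. ∎

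For a factorization, let $\mathcal G$ be the quotient of $\pi_1\Sigma_g$ by its vanishing cycles. The isomorphism type of $\mathcal G$ is invariant under Hurwitz moves and global conjugation. We base $\pi_1S$ on $\partial S$.

**Lemma 7.** *For a product of $W$ and blocks $W_{\alpha_i}$,*
$$\mathcal G\cong\pi_1\Sigma_h\big/\langle\!\langle\,\alpha_i(a)a^{-1}: a\in\pi_1S,\ \text{all }i\,\rangle\!\rangle.$$

*Proof.* Join the base point of $S$ to a branch point by an arc outside $S$, and base $\pi_1\Sigma_g$ over that branch point. Each $a\in\pi_1S$ has two lifts $a_\pm$. These lifts, together with the loops outside $S_+\cup S_-$, generate $\pi_1\Sigma_g$.

By Fact M, $\mathcal G$ is the quotient of $\pi_1\Sigma_h$ by the images under $q_*$ of the subgroups $(\alpha_i,1)\ker q_*$. Since $a_+a_-^{-1}\in\ker q_*$, the stated relations hold in $\mathcal G$.

Conversely, modulo these relations, $q_*\circ(\alpha_i,1)$ and $q_*$ agree on the generators above. So there are no further relations. ∎

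### 4.2. Encoding a presentation

Let $S'$ be the double of a pair of pants, with a small disk centered on one cuff removed. Folding $S'$ onto the pants induces a surjection $\pi_1S'\to F_2=\langle x_1,x_2\rangle$. Its kernel is normally generated by two nonseparating curves $m_1,m_2$, which are doubles of arcs. The kernel contains the boundary loop.

View $S$ as $S'$ with a tube attached, with one foot in each half. Let $a$ be the meridian of the tube, and let $b$ be a simple loop running once through the tube. Then
$$\pi_1S/\langle\!\langle a\rangle\!\rangle=\pi_1S'*\langle b\rangle.$$

Push each foot around loops in its own half. The two kinds of pushes have disjoint supports. After choosing framings on free generators, we obtain a homomorphism
$$\Pi:F_2\times F_2\to\operatorname{Mod}(S).$$
On $\pi_1S'*\langle b\rangle$, the class $\Pi(u,v)$ fixes $\pi_1S'$ and sends $b$ to $u_1^{-1}bv_2$. Here $u_1$ and $v_2$ are the copies of $u$ and $v$ in the first and second halves.

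Given the perfect presentation $Q$, set
$$\mathcal T=\{1,\ t_a,\ t_b,\ t_{m_1},\ t_{m_2},\ \Pi(x_1,x_1),\ \Pi(x_2,x_2),\ \Pi(r_1,1),\dots,\Pi(r_l,1)\}$$
and $\psi=\Pi([x_1,x_2],1)$. The factorizations $V(\mathcal T)W$ and $V(\mathcal T)W_\psi$ can be computed from the presentation.

**Suppose $Q=1$.** Conjugation by $\Pi(x_i,x_i)$ shows that the subgroup $\{u:\Pi(u,1)\in\langle\mathcal T\rangle\}$ is normal in $F_2$. It contains the $r_j$, so it is all of $F_2$. Thus $\psi$ is a commutator in $\langle\mathcal T\rangle$. By Lemma 6, the two factorizations are Hurwitz equivalent.

**Suppose $Q\ne1$.** We compute $\mathcal G$ by Lemma 7. The relations coming from a product $\alpha\beta$ follow from those coming from $\alpha$ and $\beta$.

The relations coming from a twist about a nonseparating curve amount to killing that curve. So the four twists in $\mathcal T$ reduce $\pi_1\Sigma_h$ to $F_2*\Lambda$, where $\Lambda=\pi_1\Sigma_{h-3}$. Each class $\Pi(u,v)$ then imposes exactly the relation $u=v$. Hence
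$$\mathcal G\big(V(\mathcal T)W\big)=Q*\Lambda,\qquad \mathcal G\big(V(\mathcal T)W_\psi\big)=Q^{\mathrm{ab}}*\Lambda=\Lambda.$$
By Grushko's theorem these groups have different ranks. So the factorizations are inequivalent, even allowing global conjugation.

An algorithm for either equivalence relation would therefore decide whether $Q=1$. ∎
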